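\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\title{Dispersion relations and tautological classes with compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the linearized double ramification hierarchy to construct tautological cohomology classes on $\overline{\mathcal M}_{g,1}$ that vanish on the whole boundary and are annihilated by the psi class. In genera up to $g$ we obtain at least $g^{-O(1)}\exp(\frac{2\pi}{3}\sqrt g)$ linearly independent classes of this kind. Up to a power of $g$, this is as many as the Faber--Zagier relations allow to be detected by kappa classes. The multiples of $\lambda_g\lambda_{g-1}$ form a vanishing fraction of them. The classes are leading coefficients of invariant jet differentials on a spectral curve, which we attach to any cohomological field theory over any $\mathbb Q$-algebra. The Faber--Zagier conjecture itself is not proved.
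\end{abstract}

\maketitle

\section{Introduction}

Since the Witten--Kontsevich theorem \cite{Wit91,Kon92}, the moduli spaces $\oM_{g,n}$ of stable curves have been a source of integrable systems. A cohomological field theory (CohFT) gives rise to two of them, the Dubrovin--Zhang hierarchy \cite{DZ01} and Buryak's double ramification (DR) hierarchy \cite{Bur15}. In \cite{BS24}, Buryak and Shadrin reduced the polynomiality of the first hierarchy, and its equivalence with the second, to a family of tautological relations. These relations were then established by Blot, Lewa\'nski, Sauvaget and Shadrin \cite{BLS24,BSS25}.

It is much harder to show that a relation does \emph{not} hold. The Faber--Zagier relations among the kappa classes on $\cM_g$ were proved in \cite{PP21}, and they are conjectured to be complete. Their extension to $\oM_{g,n}$, the system of $3$-spin relations \cite{Pix12,PPZ15}, is now known to be incomplete in cohomology; see \cite{CKPPPS26,OAI26}. The original conjecture is not affected by these examples. To show that a polynomial in the kappa classes is nonzero on the open moduli space, one pairs it with a class that vanishes on the boundary. Such classes are called \emph{minimal} in \cite{PZ19}. The classical ones are the multiples of $\lambda_g\lambda_{g-1}$, and Faber's Gorenstein conjecture \cite{Fab99} asserted that these suffice. Pixton \cite{Pix26} recently disproved it in genus $25$, by finding one further minimal tautological class with a computer search.

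In this paper we obtain minimal tautological classes systematically from the DR hierarchy. The argument has three steps.
\begin{itemize}
\item A class on $\oM_{g,1}$ is minimal and annihilated by $\psi_1$ exactly when its integrals against CohFTs are unchanged by certain infinitesimal Givental transformations (Theorem~\ref{thm:invariance}). Here CohFTs with nilpotent coefficients are allowed.

\item The linearized flows of the DR hierarchy span a commutative Frobenius algebra over the ring of power series in the squared wave number. This algebra has a canonical derivation. A Givental transformation preserves the algebra and multiplies the derivation by a unit (Proposition~\ref{prop:covariance}).

\item An invariant jet differential, evaluated on this algebra, is therefore a generating series of tautological classes whose first nonzero coefficient is minimal. A dimension count gives the main result, Theorem~\ref{thm:main}.
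\end{itemize}

\begin{example}
Let $\pi\colon\oM_{g,3}\to\oM_{g,2}$ forget the third point, and put
$$
M_k=\sum_{g\ge1}q^g\,\pi_*\big(\psi_3^k\lambda_g\DR_g(1,-1,0)\big).
$$
Multiply such series by gluing curves into chains. The first two series produced by the construction are $M_1$ and $M_2-\frac35M_1^2$. After one marked point is forgotten, the first starts with a zero-cycle on $\oM_{1,1}$. In the second, the zero-cycles in genus $2$ cancel, and the coefficient of $q^3$ is a minimal curve class on $\oM_{3,1}$. Polynomials in the $M_k$ alone do not give enough classes. The derivation doubles the number of generators, and this is what produces the constant $\frac{2\pi}3$.
\end{example}

We fall short of the Faber--Zagier conjecture in two respects. Our count is sharp only up to a power of $g$. Also, we prove that our classes are independent in cohomology, but not that they are separated by kappa classes; see Remark~\ref{rem:kappa}.

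Several ingredients come from elsewhere. The infinitesimal transformation is Givental's \cite{Giv01}; its use for studying tautological classes goes back to Lee \cite{Lee08} and to Faber, Shadrin and Zvonkine \cite{FSZ10}. The eigenvalues of linearized flows are the Miura invariants of Arsie and Lorenzoni \cite{AL18}. Our derivation is a form of the classical map from K\"ahler differentials to the dualizing sheaf of a Gorenstein curve. Invariant jet differentials are due to Demailly \cite{Dem97}.

\subsection*{Organization of the paper}
Section~\ref{sec:main} contains the statements. In Section~\ref{sec:invariants} we characterize minimal classes by an invariance property. The dispersion algebra is introduced in Section~\ref{sec:dispersion} and computed for the kappa classes in Section~\ref{sec:kappa}. Section~\ref{sec:spin} derives a vanishing statement from the $3$-spin relations. The main theorem is proved in Section~\ref{sec:proof}.

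\subsection*{Notation and conventions}
\begin{itemize}
\item Cohomology has rational coefficients. A class in $H^{2k}(\oM_{g,n})$ has \emph{dimension} $3g-3+n-k$.
\item We put $\kappa_j=\pi_*\psi_{n+1}^{j+1}$, where $\pi\colon\oM_{g,n+1}\to\oM_{g,n}$.
\item $p(k)$ is the number of partitions of $k$. By the Hardy--Ramanujan formula, $p(k)$ has the order of $k^{-1}\exp(\pi\sqrt{2k/3})$.
\item $\nabla=q\frac{d}{dq}$.
\end{itemize}

\section{Minimal tautological classes}\label{sec:main}

\subsection{Tautological cohomology}
Let $R_{g,n}\subset H^*(\oM_{g,n})$ be the tautological ring. Let $G_{g,n}$ be its quotient by the kernel of the intersection pairing on $R_{g,n}$. The rings $R_{g,n}$ are closed under pushforward and pullback by forgetful and gluing maps, where pullbacks to products have tautological K\"unneth components; see \cite[Appendix~A]{GP03}. By the projection formula, these operations descend to the rings $G_{g,n}$. The symbol $\sH_{g,n}$ will stand for either of the two systems $R_{g,n}$ and $G_{g,n}$.

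For integers $a=(a_1,\dots,a_n)$ with sum zero, put $D_g(a)=\lambda_g\DR_g(a)\in R_{g,n}$. This class has dimension $g-3+n$. Write $a_I=\sum_{i\in I}a_i$. We need three standard facts; see \cite{Bur15} for the first two and \cite[Theorem~5]{BSSZ15} for the third.
\begin{enumerate}
\item[(D1)] $D_g(a)$ is a homogeneous polynomial in $a$ of degree $2g$, and $D_0=1$. The class $D_g(a,0)$ is the pullback of $D_g(a)$.

\item[(D2)] The pullback of $D_g(a)$ by the nonseparating gluing map is zero. Its pullback by the separating gluing map with genus $h$ and markings $I$ on one side is
$$D_h\big((a_i)_{i\in I},-a_I\big)\otimes D_{g-h}\big((a_i)_{i\notin I},a_I\big).$$
We denote the pushforward of this product by $\Delta_{h,I}(a)$.

\item[(D3)] If $a_s\ne0$ and $a_l=0$, then
$$a_s\psi_sD_g(a)=\sum_{h}\ \sum_{I\ni s,\ I\not\ni l}a_I\,\Delta_{h,I}(a).$$
\end{enumerate}
Suppose that $a_l=a_{l'}=0$ with $l\neq l'$. Subtract the two instances of (D3), and replace $I$ by its complement in one of the remaining sums. This gives
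\begin{equation}\label{eq:two zeros}
\sum_h\ \sum_{I\ni l,\ I\not\ni l'}a_I\,\Delta_{h,I}(a)=0.
\end{equation}

\subsection{The main result}

\begin{definition}
A class $Z\in\sH_{g,1}$ is \emph{framed} if $\psi_1Z=0$ and the pullback of $Z$ by the gluing map of every stable graph with one edge is zero. Let $N_{g,d}\subset R_{g,1}$ be the space of framed classes of dimension $d$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for all $\ell\ge2$,
\begin{equation}\label{eq:main}
\sum_{g=\ell}^{3\ell}\dim N_{g,g-\ell}\ \ge\ \ell^{-C}p(2\ell).
\end{equation}
\end{theorem}

Two comparisons explain the size of this bound. A tautological multiple of $\lambda_g\lambda_{g-1}$ of dimension $g-\ell$ is the product of $\lambda_g\lambda_{g-1}$ with a polynomial of degree $\ell-1$ in $\psi_1$ and the kappa classes. These multiples contribute at most $3\ell^2p(\ell)$ to the sum~\eqref{eq:main}. In the other direction, Proposition~\ref{prop:spin} shows that the ranks of the pairings of $N_{g,g-\ell}$ with the kappa classes, summed over all $g$, add up to at most $\sum_{d\le2\ell}p(d)$.

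Let $\Gamma_g^1$ be the mapping class group of a surface of genus $g$ with one boundary component. Its classifying space is the complement of the zero section in the cotangent line bundle over $\cM_{g,1}$. By \cite{Del74}, the pure part $W_{2d}H^{2d}(\Gamma_g^1)$ is the quotient of $H^{2d}(\oM_{g,1})$ by the multiples of $\psi_1$ and the pushforwards from the boundary. Hence $N_{g,d}$ is a space of Hodge classes in the dual of this polarizable Hodge structure. Taking $\ell=\lfloor g/3\rfloor$ in Theorem~\ref{thm:main}, we get the following.

\begin{corollary}
For some constant $C$ and all large $g$,
$$\sum_{h\le g}\ \sum_{3d\le 2h}\dim N_{h,d}\ \ge\ g^{-C}\exp\left(\tfrac{2\pi}3\sqrt g\right).$$
The same bound holds with $N_{h,d}$ replaced by the space of Hodge classes in $W_{2d}H^{2d}(\Gamma_h^1)$.
\end{corollary}

\begin{remark}\label{rem:kappa}
Suppose that a nonzero class in $N_{h,d}$, with $3d\le2h$, pairs to zero with all kappa monomials. Then $\Gamma_h^1$ has a nontautological Hodge class of degree at most $4h/3$. Our argument does not exclude this possibility. If it never occurs, the corollary gives a lower bound of the same form for the tautological ring of $\cM_g$, because that ring surjects onto the tautological ring of $\Gamma_h^1$ for every $h\le g$.
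\end{remark}

\section{Framed classes as invariants of field theories}\label{sec:invariants}

\subsection{Field theories}
We only integrate CohFTs against tautological classes, so the following dual definition is convenient.

\begin{definition}
Let $K$ be a commutative $\QQ$-algebra, and let $V$ be a free $K$-module of finite rank with a perfect symmetric form $\eta$. A \emph{field theory} is a system of multilinear $S_n$-invariant maps
$$\sH_{g,n}\times V^n\to K,\qquad (X,v_1,\dots,v_n)\mapsto\langle X;v_1,\dots,v_n\rangle,$$
with the following gluing axiom. The value on the pushforward of a class by a gluing map is the product of the values at the vertices, with the bivector $\eta^{-1}$ inserted at the two glued points.

A vector $e\in V$ is a \emph{unit} if $\langle X;v_1,\dots,v_n,e\rangle=\langle\pi_*X;v_1,\dots,v_n\rangle$ for every forgetful map $\pi$, and $\langle1;v,w,e\rangle=\eta(v,w)$ on $\oM_{0,3}$.
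\end{definition}

Let $r$ be a self-adjoint operator on $V$, and let $r^\sharp\in V\otimes V$ be the corresponding bivector. Put
\begin{equation}\label{eq:delta}
\delta_r\langle X;v_1,\dots,v_n\rangle=\sum_\Gamma\frac{\langle\xi_\Gamma^*X;v_1,\dots,v_n,r^\sharp\rangle}{|\Aut\Gamma|}-\sum_{i=1}^n\langle\psi_iX;v_1,\dots,rv_i,\dots,v_n\rangle.
\end{equation}
Here $\Gamma$ runs over the stable graphs with one edge, $\xi_\Gamma$ is the gluing map, and $r^\sharp$ is inserted at the edge.

\begin{lemma}\label{lem:givental}
Suppose that $e$ is a unit and $re=0$. Then $\langle\,\cdot\,\rangle+\epsilon\,\delta_r\langle\,\cdot\,\rangle$ is a field theory over $K[\epsilon]/(\epsilon^2)$ with unit $e$.
\end{lemma}

\begin{proof}
This is the infinitesimal $R$-matrix action, and the usual verification applies; compare \cite[Section~2]{PPZ15}. Suppose that $X$ is pushed forward along an edge with half-edges $b,b'$. The first sum in~\eqref{eq:delta} then consists of the terms in which a vertex acquires a new edge, and of the excess term $-\psi_b-\psi_{b'}$ with $r^\sharp$ on the old edge. The excess term is the contribution of $b$ and $b'$ to the second sum at the vertices. This proves the gluing axiom.

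For the unit axiom, insert $e$ at the point $n+1$. The term with $\psi_{n+1}$ vanishes since $re=0$. The divisor on which $i$ and $n+1$ collide cancels the difference $\psi_i-\pi^*\psi_i$. The remaining divisors make up the preimage of the boundary of $\oM_{g,n}$. Finally, $\delta_r$ vanishes on $\oM_{0,3}$.
\end{proof}

\subsection{Adjoining a unit}\label{sec:unit}
Start with any field theory on a module $V_0$ of rank $\rho$. Put $V=V_0\oplus Ke\oplus Kf$, where $e$ and $f$ are isotropic, orthogonal to $V_0$, and $\eta(e,f)=1$. Consider a class $X$ of genus $g$ with insertions from $V_0\cup\{e,f\}$, of which $k$ lie in $V_0$.

If $f$ does not occur and $2g-2+k>0$, we push $X$ forward, forgetting the points that carry $e$, and use the given theory. In all other cases the value is $c\int X$, where
\begin{itemize}
\item $c=\eta(v,v')$ if $g=0$ and the insertions are $v,v',e,\dots,e$ with $v,v'\in V_0$;
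\item $c=1$ if $g=0$ and the insertions are $f,e,\dots,e$;
\item $c=\rho+2$ if $g=1$ and all insertions are $e$;
\item $c=0$ otherwise.
\end{itemize}

\begin{lemma}\label{lem:unit}
This defines a field theory on $V$ with unit $e$.
\end{lemma}

\begin{proof}
The unit axiom holds by construction. Write $\eta^{-1}=\eta_0^{-1}+e\otimes f+f\otimes e$. A vertex with an insertion $f$ contributes only if it has genus $0$ and all its other insertions are $e$. If $f$ occurs at a marked point, both sides of the gluing axiom therefore vanish, except in genus $0$ with insertions $f,e,\dots,e$, where they agree.

Assume that $f$ is not at a marked point, and consider a separating edge. If one side has genus $0$ and only carries $e$, then only the term with $f$ on that side can contribute, and the axiom reduces to the unit axiom. Otherwise only $\eta_0^{-1}$ contributes. After the points carrying $e$ are forgotten, each side is either stable or a two-pointed rational curve, which acts as the identity of $V_0$. So the axiom follows from the one for $V_0$.

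For a nonseparating edge the same argument applies, except when $g=1$ and all insertions are $e$. In that case $\eta_0^{-1}$ contributes $\rho$ and the other two terms contribute $2$.
\end{proof}

\subsection{The invariance criterion}

\begin{theorem}\label{thm:invariance}
A class $Z\in\sH_{g,1}$ is framed if and only if $\delta_r\langle Z;w\rangle=0$ for every field theory with unit $e$, every self-adjoint $r$ with $re=0$, and every $w\in V$.
\end{theorem}

\begin{proof}
The condition is necessary by~\eqref{eq:delta}. For the converse we construct a universal theory.

Let $U$ be a $\QQ$-vector space of large dimension with a split symmetric form $\eta$. Let $S$ be the symmetric algebra of
$$\bigoplus_{h,n}\big(\sH_{h,n}\otimes U^{\otimes n}\big)_{S_n},$$
graded by $2h-2+n$, modulo all elements of degree greater than $2g-1$. It is spanned by elements $X\otimes t$. Here $X$ is a disjoint union of classes with $n\le3(2g-1)$ marked points in total, and $t\in U^{\otimes n}$.

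For two marked points $i,j$, let $\mathrm{gl}_{ij}X$ be the pushforward by the map gluing them. Gluing preserves the degree. The differences
\begin{equation}\label{eq:ideal}
X\otimes(\eta^{-1}_{ij}\otimes t)-\mathrm{gl}_{ij}X\otimes t
\end{equation}
span an ideal, and we let $K$ be the quotient. The class of $X\otimes v_1\otimes\dots\otimes v_n$ defines a field theory on $V_0=U\otimes K$.

Call a tensor traceless if all its contractions vanish. For $\dim U\gg n$, Weyl's decomposition \cite{Wey39} writes $U^{\otimes n}$ as a direct sum over the partial matchings $\mu$ of $\{1,\dots,n\}$. The summand for $\mu$ consists of the tensors $\eta_\mu^{-1}\otimes t$ with $t$ traceless. Define a linear map $\Phi\colon S\to S$ by
$$\Phi\big(X\otimes(\eta^{-1}_\mu\otimes t)\big)=\mathrm{gl}_\mu X\otimes t\qquad(t\text{ traceless}).$$
Decomposing the tensor $t$ in~\eqref{eq:ideal}, we see that $\Phi$ kills the ideal. It is the identity on the span of the elements $X\otimes t$ with $t$ traceless. Therefore this span injects into $K$.

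Now adjoin a unit by Lemma~\ref{lem:unit}, and extend operators on $V_0$ by zero on $e$ and $f$. Choose independent vectors $v,w\in U$ spanning an isotropic plane, and take $r^\sharp=v\otimes v$. Then $rw=0$, and the hypothesis reads
$$\sum_\Gamma|\Aut\Gamma|^{-1}\,\xi_\Gamma^*Z\otimes(w\otimes v\otimes v)=0\quad\text{in }K.$$
The tensor is traceless, so this equality holds in $S$. Different graphs contribute to different direct summands of $S$, and for the loop the class $\xi_\Gamma^*Z$ is symmetric in the two half-edges. Hence $\xi^*_\Gamma Z=0$ for all $\Gamma$. Finally, choose a self-adjoint $r$ on $U$ with $rw\ne0$. We get $\psi_1Z\otimes rw=0$, so $\psi_1Z=0$.
\end{proof}

\section{The dispersion algebra}\label{sec:dispersion}

Fix a field theory with unit $e$.

\subsection{Definition}
For a polynomial $u(z)=\sum u_kz^k\in V[z]$, define an operator $L_u$ on $V[[q]]$ by
$$\eta(L_uv,w)=\sum_{g,k\ge0}q^g\big\langle\psi_3^kD_g(1,-1,0);v,w,u_k\big\rangle.$$
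These operators are the symbols of the fluxes of the DR hierarchy, linearized at the origin. They are self-adjoint. Apply~\eqref{eq:two zeros} to $a=(1,-1,0,0)$ with $l=3$, $l'=4$. Only $I=\{1,3\}$ and $I=\{2,3\}$ contribute, with opposite signs. Hence the operators $L_u$ commute.

Let $\cA$ be the algebra of all $K[[q]]$-linear operators that commute with every $L_v$, $v\in V$. Extend $v\mapsto L_v$ linearly to $V[[q]]$, and put $Bv=L_ve$. Since $B\equiv1\bmod q$, the operator $B$ is invertible. An element $x\in\cA$ is determined by $xe$, because $xBv=L_vxe$. It follows that
\begin{equation}\label{eq:cyclic}
x=L_{B^{-1}xe}.
\end{equation}
So $\cA$ is commutative, it consists of self-adjoint operators, and $x\mapsto xe$ is an isomorphism $\cA\to V[[q]]$. In particular, the functional
$$\theta(x)=\eta(xe,e)$$
makes $\cA$ a Frobenius algebra over $K[[q]]$. We call it the \emph{dispersion algebra}. It contains the elements
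$$M_k=L_{z^ke},\qquad k\ge1.$$

Define $\sigma\in\cA$ and a map $\partial\colon\cA\to\cA$ by requiring, for all $y\in\cA$,
\begin{equation}\label{eq:derivation}
\theta(y\sigma)=q\tr y,\qquad\theta(y\,\partial x)=q\tr(y\nabla x).
\end{equation}
Here $\nabla x$ is the derivative of the matrix of $x$; it need not lie in $\cA$. Since $\cA$ is commutative and the trace is cyclic,
$$\tr\big(y\nabla(x_1x_2)\big)=\tr(yx_2\nabla x_1)+\tr(yx_1\nabla x_2).$$
Thus $\partial$ is a $K$-linear derivation. For a scalar series $\varphi(q)$ we have $\partial\varphi=\sigma\nabla\varphi$.

\subsection{The associated tautological classes}
Consider a series in $V^{\otimes k}[[q]]$, $k\geq 1$, defined for every field theory with unit. We say that it has \emph{depth} $\ell$ if its coefficient of $q^g$ is a finite sum of tensors $\langle X;\cdot,\dots,\cdot,e,\dots,e\rangle$, where the classes $X$ have genus $g$ and dimension $g-\ell$ and do not depend on the theory.

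By the gluing axiom, contracting two series along one pair of indices adds their depths. Contracting two indices of one series and multiplying by $q$ raises the depth by $1$. The operator $\nabla$ preserves the depth.

The tensor $v\mapsto L_v$ and the operators $B$ and $B^{-1}=\sum_{k\ge0}(1-B)^k$ have depth $0$, while $M_k$ has depth $k$. Taking $y=L_v$ in~\eqref{eq:derivation} gives
$$\eta(\sigma e,Bv)=q\tr L_v,\qquad\eta\big((\partial x)e,Bv\big)=q\tr(L_v\nabla x).$$
Together with~\eqref{eq:cyclic}, this shows that $\sigma$ has depth $1$ and that $\partial$ raises the depth by $1$.

Let $F$ be a polynomial over $\QQ$ in the elements $M_k$, $\partial^i\sigma$ and $\partial^iM_1$, all of whose monomials have depth $\ell\ge1$. Forget the points that carry $e$. We obtain classes $Z_g(F)\in\sH_{g,1}$ of dimension $g-\ell$ such that, in every field theory with unit,
\begin{equation}\label{eq:Z}
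\eta(Fe,w)=\sum_{g\ge\ell}q^g\langle Z_g(F);w\rangle.
\end{equation}
The classes for $\sH=G$ are the images of those for $\sH=R$.

\subsection{Covariance}
Let $P(\alpha,\beta;\partial)$ be a polynomial in the variables $\partial^i\alpha$ and $\partial^i\beta$, $i\ge0$. We call it an \emph{invariant differential of weight $m$} if
$$P(u\alpha,u\beta;u\partial)=u^mP(\alpha,\beta;\partial)$$
identically in a further differential variable $u$. This is Demailly's condition for a plane curve with velocity $(\alpha,\beta)$. By a \emph{covariant of weight $m$} we mean a linear combination of products
$$M_{k_1}\cdots M_{k_j}\,P(\sigma,\partial M_1;\partial),$$
where each $P$ is an invariant differential of weight $m$.

\begin{proposition}\label{prop:covariance}
Let $F$ be a covariant of weight $m$ and depth $\ell\ge1$. If $Z_h(F)=0$ in $\sH_{h,1}$ for all $h<g$, then $Z_g(F)\in\sH_{g,1}$ is framed.
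\end{proposition}

\begin{proof}
Let $r$ be self-adjoint with $re=0$. Define a self-adjoint operator $E$ by
$$\eta(Ev,w)=\sum_{g\ge1}q^g\langle D_g(1,-1);v,w\rangle.$$
We first compute $\delta_rL_u$. By (D2), only separating edges contribute to the first sum in~\eqref{eq:delta}. If the points $1$ and $2$ lie on the same side, the other side has positive genus and all its multiplicities are zero, so the term vanishes by (D1). The remaining edges give $ErL_u+L_urE$. By (D3) with $l=3$, the terms with $\psi_1$ and $\psi_2$ give $-rEL_u-L_uEr$. The term with $\psi_3$ gives $-L_{zru}$. Therefore
$$\delta_rL_u=\big[[E,r],L_u\big]-L_{zru}.$$

Work over $K[\epsilon]/(\epsilon^2)$, and mark the objects of the deformed theory of Lemma~\ref{lem:givental} with a prime. The operator $O=1+\epsilon[E,r]$ is orthogonal and congruent to $1$ modulo $q$. The last formula says that $L'_u=OL_{u-\epsilon zru}O^{-1}$. Hence
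$$\cA'=O\cA O^{-1},\qquad M_k'=OM_kO^{-1}.$$

Identify $\cA'$ with $\cA$ by this conjugation. The right-hand sides of~\eqref{eq:derivation} do not change, because $\tr(y[O^{-1}\nabla O,x])=0$ for commuting $x$ and $y$. Write $O^{-1}e=be$ with $b\in\cA$ and $b\equiv1\bmod q$. Then $\theta'(x)=\theta(b^2x)$, and so
$$\sigma'=b^{-2}\sigma,\qquad\partial'=b^{-2}\partial.$$
Since $F$ has weight $m$, it follows that, as operators on $V[[q]]$,
$$F'=Ob^{-2m}FO^{-1},\qquad\text{and hence}\qquad F'e=Ob^{1-2m}Fe.$$

By assumption and~\eqref{eq:Z}, the vector $Fe$ is divisible by $q^g$. As $Ob^{1-2m}\equiv1\bmod q$, the vectors $Fe$ and $F'e$ have the same coefficient of $q^g$. Thus $\delta_r\langle Z_g(F);w\rangle=0$ for all $w$, and Theorem~\ref{thm:invariance} applies.
\end{proof}

\section{The dispersion algebra of the kappa classes}\label{sec:kappa}

In this section we show that nonzero covariants give nonzero series of classes.

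\subsection{A differential equation}
Let $K=\QQ[s_1,s_2,\dots]$. Integration against $\Omega_{g,n}=\exp(\sum s_j\kappa_j)$ is a field theory of rank $1$, for either choice of $\sH$. Put $T(z)=\exp(-\sum s_jz^j)$, so that $\Omega_{g,n+1}T(\psi_{n+1})=\pi^*\Omega_{g,n}$. Define
$$\mu_k=\sum_{g\ge0}q^g\int_{\oM_{g,3}}D_g(1,-1,0)\,\Omega_{g,3}\,\psi_3^kT(\psi_3).$$
Then $\mu_0=1$, and for $k\ge1$ we have $\mu_k=\sum_{g\ge1}q^g\int_{\oM_{g,2}}D_g(1,-1)\kappa_{k-1}\Omega_{g,2}$. Since $\kappa_0=2g$ on $\oM_{g,2}$,
\begin{equation}\label{eq:s-derivative}
\frac{\partial\mu_1}{\partial s_j}=2\nabla\mu_{j+1}.
\end{equation}

\begin{lemma}\label{lem:ode}
For $k\ge1$ we have $(2\nabla+1)\mu_k=\mu_{k-1}\,(2\nabla+1)\mu_1$.
\end{lemma}

\begin{proof}
Put $\omega_k(t)=t\mu_k(t^2q)$. For $a_1+a_2+a_3=0$, put
$$\nu_k(a)=\sum_{g\ge0}q^g\int_{\oM_{g,4}}D_g(a_1,a_2,a_3,0)\,\Omega_{g,4}\,T(\psi_3)\,\psi_4^kT(\psi_4).$$
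Take~\eqref{eq:two zeros} for $(a_1,a_2,a_3,0,0)$ with $l=4$, $l'=5$. Integrate it against
$$\Omega_{g,5}\,T(\psi_3)\,\psi_4^kT(\psi_4)\,\psi_5T(\psi_5),$$
and sum over $g$ with weight $q^g$.

The terms with $I=\{3,4\}$ and $I=\{1,2,4\}$ contain a three-pointed vertex with multiplicities $(a_3,-a_3,0)$ and a psi class. Only positive genus contributes at this vertex, so these terms are divisible by $a_3^3$. The other terms give
$$\big(\omega_k(a_1)+\omega_k(a_2)\big)\nu_1(a)\equiv\big(\omega_1(a_1)+\omega_1(a_2)\big)\nu_k(a)\pmod{a_3^3}.$$
Every coefficient of $q^g$ is a polynomial in $a$. Divide by $a_3$ and set $a=(1,-1,0)$. Since $\omega_k$ is odd, we get $\omega_k'(1)\nu_1=\omega_1'(1)\nu_k$ at this point. Now $\omega_k'(1)=(2\nabla+1)\mu_k$, and forgetting the third point gives $\nu_k(1,-1,0)=\mu_{k-1}$ by the string equation.
\end{proof}

\begin{lemma}\label{lem:independent}
The series $\mu_k$, $k\ge1$, and $\nabla^i\mu_1$, $i\ge1$, are algebraically independent over $\QQ$.
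\end{lemma}

\begin{proof}
Write $q=t^2$, and define $x(t)$ by $x(0)=0$ and $tx'(t)=(t\mu_1)'$. Lemma~\ref{lem:ode} says that $(t\mu_k)'=x'(t)\cdot t\mu_{k-1}$. Hence
\begin{equation}\label{eq:moments}
\mu_k=\frac1{k!}\int_0^1\big(x(t)-x(ut)\big)^k\,du.
\end{equation}
At $s=0$, only genus $1$ contributes to $\mu_1$, and $\int D_1(1,-1)=\frac1{24}$. So $\mu_1=q/12$ and $x=q/8$. In particular, each $\mu_k$ is then a nonzero multiple of $q^k$.

We compute the Jacobian matrix with respect to the $s_j$ at $s=0$. By~\eqref{eq:s-derivative}, we can rescale the $j$th column by a nonzero number so that the entry of $\mu_1$ is $q^{j+1}$. The entry of $\nabla^i\mu_1$ is then $(j+1)^iq^{j+1}$, and the variation of $x$ is $\frac{2j+3}{2j+2}q^{j+1}$. By~\eqref{eq:moments}, the entry of $\mu_k$ is $b_k(j)q^{j+k}$, where
$$b_k(j)=\frac{8^{1-k}}{(k-1)!}\cdot\frac{2j+3}{2j+2}\int_0^1(1-u^2)^{k-1}(1-u^{2j+2})\,du.$$
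For $k\ge2$, the rational function $b_k$ has a pole at $j=-k-\frac12$, where $b_2,\dots,b_{k-1}$ are regular. So the functions $b_k(j)$, $k\ge2$, and $(j+1)^i$, $i\ge0$, are linearly independent on the positive integers. Any finite set of rows of the Jacobian matrix therefore has a nonzero maximal minor, and the Jacobian criterion applies.
\end{proof}

\subsection{Nonvanishing}
In the variables $\alpha,\beta$, put
$$y_1=\beta/\alpha,\qquad y_{i+1}=\alpha^{-1}\partial y_i.$$
These rational expressions do not change when $\alpha$, $\beta$ and $\partial$ are all multiplied by $u$.

\begin{proposition}\label{prop:nonzero}
Let $F$ be a covariant of weight $m$ and depth $\ell\ge1$. Suppose that, as a formal expression, $F=\alpha^mQ(M_1,M_2,\dots;y_1,y_2,\dots)$ with a nonzero polynomial $Q$. Then $Z_g(F)\ne0$ in $G_{g,1}$ for some $g$.
\end{proposition}

\begin{proof}
Adjoin a unit to the theory $\Omega$ as in Section~\ref{sec:unit}, and let $v_0$ be the basis vector of $V_0$. All operators in $\cA$ preserve $Kf$, and hence its orthogonal complement $Kv_0\oplus Kf$. Their action on the quotient is a character
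$$\chi\colon\cA\to K[[q]],\qquad\chi(x)=\eta(xv_0,v_0),$$
and $\chi(M_k)=\mu_k$.

In the algebra $\cA/q\cA=V$ we have $v_0^2=v_0+f$ and $v_0f=f^2=0$. So $v_0+f$ is an idempotent. It splits off a factor of rank $1$, the projection onto which is $\chi$ modulo $q$. The idempotent lifts to $\cA$, so $\cA=K[[q]]\times\cA_1$ and $\chi$ is the first projection. By~\eqref{eq:derivation}, $\chi(\sigma)=q+O(q^2)$.

A derivation annihilates idempotents, so $\chi(\partial x)=\chi(\sigma)\nabla\chi(x)$. Consequently
$$\chi(F)=\chi(\sigma)^m\,Q(\mu_1,\mu_2,\dots;\nabla\mu_1,\nabla^2\mu_1,\dots).$$
This is nonzero by Lemma~\ref{lem:independent}. Hence $Fe\ne0$, and~\eqref{eq:Z} with $\sH=G$ finishes the proof.
\end{proof}

\section{A consequence of the $3$-spin relations}\label{sec:spin}

Consider the Faber--Zagier series
$$C_0(z)=\sum_{j\ge0}A_jz^j,\qquad C_1(z)=\sum_{j\ge0}\frac{6j+1}{6j-1}A_jz^j,\qquad A_j=\frac{(6j)!}{(3j)!\,(2j)!},$$
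and put $C_{3l}=z^lC_0$ and $C_{3l+1}=z^lC_1$. For $k\ge1$ with $k\not\equiv2\bmod3$, let $c_k$ be a variable of weight $k$. Set
\begin{equation}\label{eq:family}
T_c(z)=\frac{C_0+\sum_kc_kC_k}{1-c_1}=1+O(z).
\end{equation}
For a series $T=\exp(-\sum s_jz^j)$, write $\Omega(T)=\exp(\sum s_j\kappa_j)$.

We use Pixton's relations \cite{Pix12} on $\oM_{g,1}$, proved in \cite{PPZ15}, in the following form.
\begin{enumerate}
\item[(FZ)] In the part of $\Omega(T_c)$ lying in $H^{2d}(\oM_{g,1})$, the coefficient of any monomial in the $c_k$ of weight less than $3d-g$ is a combination of tautological multiples of $\psi_1$ and tautological boundary classes.
\end{enumerate}
There is no parity condition here, since the marked point may carry either $C_0(\psi_1)$ or $C_1(\psi_1)$. The denominator in~\eqref{eq:family} changes the usual generating series by a power of $1-c_1$, which does not affect the statement.

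\begin{proposition}\label{prop:spin}
If $G_{g,1}$ contains a nonzero framed class of dimension $d$, then $3d\le2g$.
\end{proposition}

\begin{proof}
\emph{Step} 1. Put $k_i=\lfloor3i/2\rfloor$. We claim that $C_{k_0},\dots,C_{k_i}$ are linearly independent modulo $z^{i+1}$.

Let $\gamma_1,\gamma_2,\dots$ be the sequence $\frac16,\frac56,\frac76,\frac{11}6,\dots$. We have $A_{j-1}/A_j=j/(12(6j-1)(6j-5))$. It follows that the coefficient of $z^j$ in $C_{k_i}$, divided by $A_j$, is given for all $j\ge0$ by a rational function of $j$. This function is bounded at infinity. Its poles are simple, lie in $\{\gamma_1,\dots,\gamma_i\}$, and include $\gamma_i$ if $i\ge1$.

A nontrivial combination of $C_{k_0},\dots,C_{k_i}$ thus corresponds to a nonzero polynomial of degree at most $i$, divided by $\prod_{l\le i}(j-\gamma_l)$. It cannot vanish at all of $j=0,\dots,i$. This proves the claim.

\emph{Step} 2. Write $T=\sum T_jz^j$. By Step 1, for each $i\ge1$ there is a linear form $\zeta_i$ in $T_0,\dots,T_i$ that vanishes on $C_{k_0},\dots,C_{k_{i-1}}$ and takes the value $1$ on $C_{k_i}$. Its coefficient of $T_i$ is nonzero, by the claim for $i-1$. We have
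\begin{equation}\label{eq:leading}
\zeta_i(T_c)=c_{k_i}+(\text{terms of higher weight}).
\end{equation}

Let $Z\in G_{g,1}$ be a nonzero framed class of dimension $d$. It pairs to zero with tautological multiples of $\psi_1$ and with tautological boundary classes. So it pairs nontrivially with some kappa monomial. Hence $\varphi(T)=\int Z\,\Omega(T)$ is a nonzero polynomial of weighted degree $d$ in $T_1,T_2,\dots$, where $T_0=1$. It can be written as
$$\varphi=\sum_{|\tau|\le d}\varphi_\tau\prod_i\zeta_{\tau_i},$$
where $\tau$ runs over partitions.

Among the $\tau$ with $\varphi_\tau\ne0$, choose one that minimizes $\sum_ik_{\tau_i}$. By~\eqref{eq:leading}, the monomial $\prod_ic_{k_{\tau_i}}$ occurs in $\varphi(T_c)$ with coefficient $\varphi_\tau$. Its weight is at most $3d/2$. By (FZ), its weight is at least $3d-g$. Therefore $3d\le2g$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

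\subsection{Counting invariant differentials}

\begin{lemma}\label{lem:jets}
Let $k$ be large, and put $J=\lceil3\sqrt k\log k\rceil$ and $m=k+2J$. There is a space $\mathcal Q$ of polynomials in $y_1,y_2,\dots$, homogeneous of degree $J$, such that $\dim\mathcal Q\ge p(k)/2$ and $\alpha^mQ$ is an invariant differential of weight $m$ for every $Q\in\mathcal Q$.
\end{lemma}

\begin{proof}
Put $\Sigma=\sum_{i<k-J}p(i)$. By the Hardy--Ramanujan formula, $\Sigma=o(p(k))$.

Consider the monomials $y_{i_1}\cdots y_{i_J}$ with $\sum(i_l-1)=k$. They correspond to partitions of $k$ with at most $J$ parts. Removing the first column injects the other partitions of $k$ into the partitions of size less than $k-J$. So there are at least $p(k)-\Sigma$ such monomials.

Let $Q$ be a combination of them. The expression $\alpha^mQ$ has the required transformation law, and its denominator is a power of $\alpha$. We must find conditions under which the denominator cancels. Substitute
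$$\partial=\frac d{dt},\qquad\alpha=\partial(t^2),\qquad\beta=\partial\Big(\sum_{j\ge1}w_jt^j\Big).$$
Then $y_i$ is a combination of the terms $w_jt^{j-2i}$ with numerical coefficients. So $\alpha^mQ$ becomes a combination of the terms
$$w_{j_1}\cdots w_{j_J}\,t^{\sum(j_l-1)-(k-J)}.$$
At most $\Sigma$ of these terms have a negative exponent. Let $\mathcal Q$ be the space of those $Q$ for which their coefficients vanish. Then $\dim\mathcal Q\ge p(k)-2\Sigma\ge p(k)/2$.

Suppose that $Q\in\mathcal Q$ and $\alpha^mQ=P/\alpha^b$, with $b>0$ and $P$ not divisible by $\alpha$. Choose complex power series $\alpha(t)$ and $\beta(t)$ with $\alpha(0)=0$ and $\alpha'(0)\ne0$, such that $P$ does not vanish at $t=0$. Then $\alpha^mQ$ has a pole at $t=0$. A change of parameter makes $\int_0^t\alpha$ equal to $t^2$, and it multiplies $\alpha^mQ$ by a unit. This contradicts the definition of $\mathcal Q$. Hence $\alpha^mQ$ is a polynomial.
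\end{proof}

\subsection{Conclusion}
Let $\ell$ be large, put $k=\lfloor\ell/2\rfloor$, and take $J$, $m$ and $\mathcal Q$ from Lemma~\ref{lem:jets}. Under the substitution $\alpha=\sigma$, $\beta=\partial M_1$, the variables $\partial^i\alpha$ and $\partial^i\beta$ have depths $i+1$ and $i+2$. Both have weight $i+1$. So for $Q\in\mathcal Q$ the differential $\alpha^mQ$ has depth $m+J=k+3J$.

Let $W$ be the span of the products of these differentials with the monomials in $M_1,M_2,\dots$ of depth $\ell-k-3J$. It consists of covariants of weight $m$ and depth $\ell$. Since $\sqrt{\ell-k-3J}=\sqrt{\ell/2}-O(\log\ell)$, we have
$$\dim W\ge\tfrac12\,p(k)\,p(\ell-k-3J)\ge\ell^{-C}p(2\ell)$$
for some constant $C$.

Let $F\in W$ be nonzero. By Proposition~\ref{prop:nonzero}, there is a least $g$ such that $Z_g(F)\ne0$ in $G_{g,1}$. This class is framed by Proposition~\ref{prop:covariance} with $\sH=G$. Proposition~\ref{prop:spin} gives $3(g-\ell)\le2g$, that is, $g\le3\ell$. In particular, $Z_g(F)\ne0$ in $R_{g,1}$ for some $g\le3\ell$.

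Now let $W_g\subset W$ consist of those $F$ for which $Z_h(F)=0$ in $R_{h,1}$ for all $h<g$. We have shown that
$$W=W_\ell\supset W_{\ell+1}\supset\dots\supset W_{3\ell+1}=0.$$
By Proposition~\ref{prop:covariance} with $\sH=R$, the map $F\mapsto Z_g(F)$ embeds $W_g/W_{g+1}$ into $N_{g,g-\ell}$. Summing over $g$ gives~\eqref{eq:main} for large $\ell$.

For any $\ell$, the same argument with $W=\QQ M_1^\ell$ shows that the left-hand side of~\eqref{eq:main} is positive. So the remaining values of $\ell$ are covered by increasing $C$. \qed

\end{document}
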